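\documentclass[a4paper,12pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{geometry}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{remark}{Remark}[section]
\def\R{\mathbb{R}}
\def\C{\mathbb{C}}
\def\Q{\mathbb{Q}}
\def\cP{\mathcal{P}}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\begin{document}
\title{At most one Landau level survives\\
a translation invariant perturbation}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We consider a charged quantum particle in the plane, in fields
depending on one Cartesian coordinate. We prove that, unless the field
is uniform, the Hamiltonian has at most one eigenvalue and the rest of
its spectrum is absolutely continuous. This holds for all magnetic
fields of constant sign with infinite flux on both sides, and for
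electric perturbations of the Landau Hamiltonian. No smoothness or
smallness is required, and the bound is optimal. We deduce an analogue
of Bertrand's theorem: when both fields are bounded and allowed to vary,
only the Landau Hamiltonian has pure point spectrum. The Pauli and
Dirac operators are also treated.
\end{abstract}

\section{Introduction and statement of the main result}

The spectrum of a charged particle in a uniform planar magnetic field
$b>0$ consists of the Landau levels $(2n+1)b$, each of them an eigenvalue
of infinite multiplicity. When the field varies in one direction, the
levels are expected to open into bands of absolutely continuous spectrum.
Iwatsuka \cite{Iwa} proved this for two classes of fields, and it was
conjectured in \cite[Sect.~6.5]{CFKS} for every nonconstant field.
The difficulty is to show that certain analytic functions, the band
functions, are not constant. In related models this can fail: there are
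nonconstant Pauli operators \cite{NV} and periodic electric perturbations
\cite{Dan} for which an excited level remains an eigenvalue. One is thus
led to ask how many levels can survive.

In this paper we show that the answer is one. If two levels survive,
whichever they are and however large the perturbation is, then the
field is uniform.

Let $B,V\in L^\infty_{\rm loc}(\R)$ be real, put $A(x):=\int_0^xB$, and
consider in $L^2(\R^2)$ the operator
\begin{equation}\label{ham}
H=-\partial_x^2+(-i\partial_y-A(x))^2+V(x)\ ,
\end{equation}
defined through its quadratic form. We assume that
\begin{itemize}
\item[(H1)] $A(x)\to\pm\infty$ as $x\to\pm\infty$;
\item[(H2)] there is $x_0$ such that $(x-x_0)(A(x)-A(x_0))\geq0$ for all $x$;
\item[(H3)] $V$ is bounded from below.
\end{itemize}

\begin{remark}
(H1) and (H2) hold if $B\geq0$ has infinite integral on both half
lines, in particular in Iwatsuka's setting $0<b_-\leq B\leq b_+$. Given
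(H1), it is enough for (H2) that $B\geq0$ on some half line. Negative
fields are reduced to positive ones by complex conjugation.
\end{remark}

\begin{remark}
Assumption (H2) enters only in the proof of Lemma~\ref{poly}, where it
provides a sign. We do not know whether our results remain true
without it.
\end{remark}

The Fourier transform in $y$ decomposes $H$ into the operators
\[
h(k)=-\frac{d^2}{dx^2}+(k-A(x))^2+V(x)\ ,\qquad k\in\R\ .
\]
Their eigenvalues $\lambda_0(k)<\lambda_1(k)<\dots$ are the band
functions, and a band is called flat if its band function is constant.
Our main result concerns three models:
\begin{itemize}
\item[(I)] the purely magnetic one, $V=0$;
\item[(II)] the electric one, in which $B$ is constant;
\item[(III)] the Pauli one, $V=B$.
\end{itemize}

\begin{theorem}\label{main}
Assume (H1)--(H3) and one of (I), (II), (III). If $B$ and $V$ are not
both constant, then $H$ has at most one eigenvalue, and it is purely
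absolutely continuous on the orthogonal complement of its eigenvectors.
\end{theorem}

\begin{remark}
The bound is attained in each of the three models
(Appendix~\ref{examples}). So the conjecture of \cite{CFKS} cannot hold
word for word, and Theorem~\ref{main} shows that it fails for at most
one band. Some relation between $B$ and $V$ is needed, since for $V=-B$
there can be two eigenvalues \cite{NV}. For unrelated $B$ and $V$ we have
the following statement.
\end{remark}

\begin{theorem}\label{bertrand}
Let $B$ and $V$ be bounded and assume (H1), (H2). If the lowest band and
two other bands are flat, then $B$ and $V$ are constant. In particular,
$H$ has pure point spectrum only if it is a Landau Hamiltonian up to an
additive constant.
\end{theorem}

This is a counterpart of Bertrand's theorem \cite{Ber}, which singles
out the Keplerian and the harmonic potentials by the periodicity of all
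bounded orbits. Here $k$ plays the role of the angular momentum and
$h(k)$ that of the radial Hamiltonian.

Earlier work on model (I) \cite{Iwa,MP,EK,Tus,EKT,Mai} gives sufficient
conditions for absolute continuity. These restrict the shape of the
field, typically through its behaviour at infinity. To our knowledge no
bound on the number of eigenvalues was available for a general field.
The works \cite{NV,Dan} go in the opposite direction and construct
operators with a prescribed flat level. The link between flat levels and
Toda chains is that of Novikov and Veselov \cite{NV}, and our examples
follow their method. We prove all we need about a single flat band in
order to be self-contained. The contribution of this paper is that two
flat bands are incompatible.

\medskip
The plan of the proof is borrowed from the study of the central force
problem by Bambusi, Fus\`e and Sansottera \cite{BFS}. There, an analytic
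function which measures nondegeneracy is either nontrivial or identically
zero. In the second case the potential solves two differential equations,
whose only common solutions are Bertrand's potentials. The phase space is
split according to whether or not one is close to a minimum of the
energy, and away from the minimum the decisive role is played by a logarithm.

In our case each flat band forces the field to solve a differential
equation, namely a finite Toda chain with a coercive energy. Two flat
bands give two chains, of different lengths $m$ and $n$. Since $m$ and
$n$ are arbitrary, their common solutions cannot be found by symbolic
elimination as in \cite{BFS}, and we replace it by two arguments.

First we work near the minimum of the energy. The frequencies of small
oscillations are given by the zeros of a combination of Laguerre
polynomials, which turns out to be irreducible over $\Q$. Hence the two
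chains have no frequency in common, and there are no small nonconstant
common solutions.

Second we exclude large ones. The common solutions form a semialgebraic
set, whereas the energy contains a logarithm. A nonconstant common
solution of least energy would make the logarithm an algebraic function.

\section{Flat bands and Toda chains}

By (H1) and (H3) the operators $h(k)$ have compact resolvent and a
common form domain, and their eigenvalues are simple and real analytic in
$k$. Therefore $H$ is unitarily equivalent to the direct sum of the
operators of multiplication by $\lambda_j$ in $L^2(\R)$. Each summand is
either a multiple of the identity or purely absolutely continuous (see
\cite{Iwa} and \cite[Sect.~XIII.16]{RS}). So the eigenvalues of $H$ are
the values of the flat bands, and all we have to do is to count these.

After a translation in $x$ and a shift of $k$ we may assume that $x_0=0$
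and $A(0)=0$, so that $xA(x)\geq0$. We put $\Phi(x):=\int_0^xA$. Primes
denote derivatives in $x$, and identities involving $B$ or $V$ hold
almost everywhere. The function $\psi=e^{kx-\Phi}u$ solves the
differential equation $h(k)\psi=E\psi$ if and only if
\begin{equation}\label{equ}
u''+2(k-A)u'+(E-B-V)u=0\ .
\end{equation}

\begin{lemma}\label{poly}
Assume (H1)--(H3) and $\lambda_j\equiv E$. Then there are $n\geq0$ and a
solution of \eqref{equ} of the form
\[
u(x,k)=k^n+u_1(x)k^{n-1}+\dots+u_n(x)\ ,\qquad
u_i\in W^{2,\infty}_{\rm loc}(\R)\ ,
\]
with the following properties:
\begin{itemize}
\item[(i)] there are distinct real $\kappa_i$ and positive $p_i$ such that
\[
u(0,k)=\prod_{i=1}^n(k-\kappa_i)\ ,\qquad
\frac{u'(0,k)}{u(0,k)}=-\sum_{i=1}^n\frac{p_i}{k-\kappa_i}\ ;
\]
\item[(ii)] if $n=0$ then $B+V=E$, and this is the case when $j=0$.
\end{itemize}
\end{lemma}

We now introduce the chains. Fix $b>0$ and an integer $g\geq0$. For
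$n\geq1$ let $S_n$ be the positive definite symmetric matrix of the
quadratic form
\[
g\xi_0^2+\sum_{j=0}^{n-1}(\xi_j-\xi_{j+1})^2\ ,\qquad \xi_n:=0\ ,
\]
and let $\nu=(\nu_0,\dots,\nu_{n-1})$ with $\nu_j:=n-j$. Note that
\begin{equation}\label{Snu}
S_n\nu=(1+gn,0,\dots,0)\ .
\end{equation}
On $\cP_n:=(0,\infty)^n\times\R^n\ni(W,v)$ consider the system
\begin{equation}\label{toda}
W_j'=v_jW_j\ ,\qquad v'=-S_n(W-2b\nu)\ ,
\end{equation}
which we call the chain of length $n$. With $W_n:=0$, the second
equation reads
\begin{equation}\label{toda2}
v_0'=2b(1+gn)-(1+g)W_0+W_1\ ,\qquad
v_j'=W_{j-1}-2W_j+W_{j+1}\quad(1\leq j<n)\ .
\end{equation}
The only equilibrium is $(2b\nu,0)$. Differentiation shows that the energy
\begin{equation}\label{energy}
G_n:=K_n-2b\ln\tau_n\ ,\qquad
K_n:=\frac12\,v\cdot S_n^{-1}v+\sum_jW_j\ ,\qquad
\tau_n:=\prod_jW_j^{\nu_j}\ ,
\end{equation}
is conserved.

\begin{remark}\label{bounded}
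The sublevels of $G_n$ are compact in $\cP_n$. Hence all solutions are
global, bounded and real analytic. Write
$\langle f\rangle:=\lim_{X\to\infty}\frac1{2X}\int_{-X}^Xf$. Since
$W-2b\nu=-S_n^{-1}v'$ and $v$ is bounded, $\langle W_j\rangle=2b\nu_j$.
If $W_0$ is constant, then \eqref{toda2} shows successively that all
the $W_j$ are constant, so the solution is the equilibrium.
\end{remark}

\begin{lemma}\label{chain}
Under the assumptions of Theorem~\ref{main}, let $B$ and $V$ be not both
constant, and put $g=2,0,1$ in the models (I), (II), (III) respectively.
If $E$ is an eigenvalue of $H$, then $b:=\langle B\rangle$ exists and is
positive, and there are $n\geq1$ and a solution of the chain of length
$n$ such that
\[
W_0=E-B-V\ .
\]
\end{lemma}

Both lemmas are proved in Section~\ref{prooflemmas}.

\section{Statement of the rigidity result and of a further spectral result}

The core of the paper is the following theorem on ordinary differential
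equations.

\begin{theorem}\label{rigid}
Let $b>0$, let $g\geq0$ be an integer and let $1\leq m<n$. Consider a
solution $(W,v)$ of the chain of length $m$ and a solution
$(\widetilde W,\tilde v)$ of the chain of length $n$. If
$\widetilde W_0-W_0$ is constant, then both solutions are equilibria.
\end{theorem}

\begin{proof}[Proof of Theorem~\ref{main}]
Suppose that $E<\widetilde E$ are eigenvalues. Lemma~\ref{chain} gives
solutions of two chains, with the same $g$ and $b$ and with lengths $m$
and $n$, such that $\widetilde W_0-W_0=\widetilde E-E$. Taking averages
we get $\widetilde E-E=2b(n-m)$, so $m<n$. By Theorem~\ref{rigid}, $W_0$
is constant, and so is $B+V$. In each of the three models this means that
$B$ and $V$ are constant, against the assumption.
\end{proof}

Theorem~\ref{main} extends to particles with spin. For bounded $B$ let
$Q$ be the closure of $-i\partial_x+i(-i\partial_y-A)$. Then $Q^*Q$ and
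$QQ^*$ are the operators \eqref{ham} with $V=-B$ and $V=B$ respectively.
The Dirac operator is
$\left(\begin{smallmatrix}0&Q^*\\Q&0\end{smallmatrix}\right)$, and its
square $Q^*Q\oplus QQ^*$ is the Pauli operator.

\begin{theorem}\label{spin}
Let $B$ be bounded and nonconstant, and assume (H1), (H2). Then the
Pauli operator has at most one nonzero eigenvalue $E$, and the Dirac
operator has no eigenvalues other than $0$ and $\pm\sqrt E$. Neither has
singular continuous spectrum.
\end{theorem}

\begin{proof}
By polar decomposition, $Q^*Q$ and $QQ^*$ are unitarily equivalent on the
orthogonal complements of their kernels. Apply Theorem~\ref{main} to
$QQ^*$. The claim on the Dirac operator follows because the map
$t\mapsto t^2$ is at most two to one and sends null sets to null sets.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{bertrand}]
If $\lambda_0\equiv E_0$, then $V=E_0-B$ by Lemma~\ref{poly}(ii), that is,
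$H-E_0=Q^*Q$. The two other flat bands give two nonzero eigenvalues of
the Pauli operator. By Theorem~\ref{spin}, $B$ is constant, and then so is
$V$. Finally, if $H$ has pure point spectrum, all the bands are flat.
\end{proof}

\section{Proof of Lemmas \ref{poly} and \ref{chain}}\label{prooflemmas}

Assume (H1)--(H3) and $\lambda_j\equiv E$. For $k\in\C$ put
$U_k:=(k-A)^2+V-E$. We say that a solution of $\psi''=U_k\psi$
\emph{decays} at $+\infty$ (at $-\infty$) if $\psi'$ and
$(1+A^2+|V|)^{1/2}\psi$ are square integrable there. For real $k$, the
nonzero solutions decaying at both ends are the eigenfunctions of $h(k)$
with eigenvalue $E$.

\begin{lemma}\label{weyl}
For every $k\in\C$ the solutions decaying at $+\infty$ form a line, and
they also decay at $-\infty$. If $\psi$ spans this line, then
$M(k):=\psi'(0)/\psi(0)$ defines a holomorphic map from $\C$ to the
Riemann sphere.
\end{lemma}

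\begin{proof}
Let $|k|<\rho$. If $X=X(\rho)$ is large, then on $[X,\infty)$ both
$\re U_k$ and $|U_k|$ are comparable to $1+A^2+|V|$. By the Lax--Milgram
theorem there is exactly one solution $\chi$ decaying at $+\infty$ with
$\chi(X)=1$. It is holomorphic in $k$, and the only decaying solution
vanishing at $X$ is zero. If $\theta$ is a test function with
$\theta(X)=1$, then
$\chi'(X)=-\int_X^\infty(\chi'\theta'+U_k\chi\theta)$, which is
holomorphic. Hence the Cauchy data of $\chi$ at $0$ are holomorphic too.

This defines a holomorphic map $M_+$ from $\C$ to the sphere, and the
same construction at $-\infty$ defines $M_-$. They agree for real $k$,
because $E$ is an eigenvalue of $h(k)$. So they agree everywhere.
\end{proof}

\begin{lemma}\label{rational}
There are $n\geq0$, real $\alpha,\beta$, distinct real $\kappa_i$ and
positive $p_i$ such that
\begin{equation}\label{M}
M(k)=\alpha k+\beta-\sum_{i=1}^n\frac{p_i}{k-\kappa_i}\ .
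\end{equation}
\end{lemma}

\begin{proof}
Integrating by parts we get
\begin{equation}\label{green}
\psi'(0)\overline{\psi(0)}
=\int_{-\infty}^0\bigl(|\psi'|^2+U_k|\psi|^2\bigr)
=-\int_0^\infty\bigl(|\psi'|^2+U_k|\psi|^2\bigr)\ .
\end{equation}
For $k=s+it$ the imaginary part of this quantity is
\[
2t\int_{-\infty}^0(s-A)|\psi|^2=2t\int_0^\infty(A-s)|\psi|^2\ .
\]
By (H1) and (H2), the first integral is positive if $s\geq0$, and the
second is positive if $s\leq0$. Thus for $t\neq0$ we have
$\psi(0)\neq0$ and $\im M(k)/t>0$. So $M$ is a meromorphic Herglotz
function, and its poles are real.

Choose $C_0\geq0$ with $V-E\geq-C_0$. For real $k$ with $k^2>C_0$,
(H2) gives
\begin{equation}\label{forbidden}
U_k(x)\geq k^2-C_0>0\qquad\text{whenever } kx\leq0\ .
\end{equation}
For such $k$, \eqref{green} shows that $\psi(0)\neq0$. Hence there are
finitely many poles. The measure in the Nevanlinna representation of $M$
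is carried by them, and this gives \eqref{M}.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{poly}]
Put $P(k):=\prod_i(k-\kappa_i)$. Let $\psi(x,k)$ be the solution whose
Cauchy data at $0$ are the polynomials $P$ and $MP$. It is entire in $k$,
and for every $k$ it is nonzero and decays at both ends. Put
$u:=e^{-kx+\Phi}\psi$.

The function $a:=\psi'-(k-A)\psi$ satisfies, together with $\psi$,
\[
\psi'=(k-A)\psi+a\ ,\qquad a'=-(k-A)a+(B+V-E)\psi\ .
\]
Gronwall's inequality for $|\psi|^2+|a|^2$ yields
\begin{equation}\label{growth}
|\psi(x,k)|\leq C_x(1+|k|)^{n+1}e^{|\re k|\,|x|}\ .
\end{equation}
Fix $x>0$. By \eqref{growth}, $u(x,\cdot)$ is of exponential type, and it
is $O(|k|^{n+1})$ at infinity in the half plane $\re k\geq0$. For real
$k<-\sqrt{C_0}$, \eqref{forbidden} and the maximum principle give
\[
|\psi(x,k)|\leq|P(k)|\,e^{-x\sqrt{k^2-C_0}}
\leq|P(k)|\,e^{kx+x\sqrt{C_0}}\ .
\]
So the same bound for $u$ holds on the negative axis. The
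Phragm\'en--Lindel\"of principle, applied to $u/(k-1)^{n+1}$ in the two
remaining quadrants, extends it to the whole plane. Hence $u(x,\cdot)$ is
a polynomial of degree at most $n+1$. For $x<0$ the argument is the same,
with $k$ replaced by $-k$.

By Lagrange interpolation the coefficients of $u$ belong to
$W^{2,\infty}_{\rm loc}$. Insert $u$ in \eqref{equ}. The terms of degree
$n+2$ show that the coefficient of $k^{n+1}$ does not depend on $x$. It
vanishes at $x=0$, hence everywhere. The terms of degree $n+1$ then show
that the coefficient of $k^n$ is identically $1$. In particular
$u'(0,k)=(M(k)-k)P(k)$ has degree less than $n$. So $\alpha=1$ and
$\beta=0$, which proves (i).

If $n=0$, then $u=1$ and \eqref{equ} gives $B+V=E$. If $j=0$, then for
real $k$ the function $\psi(\cdot,k)$ is a ground state and has no zeros.
So $P$ has no real roots, and $n=0$.
\end{proof}

The next lemma is a form of the chain of Laplace transformations of
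\cite{NV}. Given a solution of \eqref{toda}, put $c:=2b(1+gn)$ and define
$A_0,\dots,A_n$ by
\begin{equation}\label{Aj}
A_0(0)=0\ ,\qquad 2A_0'+gW_0=c\ ,\qquad A_{j+1}=A_j-\tfrac12v_j\ .
\end{equation}
Define monic polynomials $P_j$ in $k$, of degree $n-j$, by $P_{n+1}=0$,
$P_n=1$ and
\begin{equation}\label{Pj}
P_j=(k-A_{j+1})P_{j+1}-\tfrac14W_{j+1}P_{j+2}\ ,\qquad 0\leq j<n\ .
\end{equation}

\begin{lemma}\label{laplace}
One has $P_j'=-\frac12W_jP_{j+1}$ for $0\leq j\leq n$, and
\[
P_0''+2(k-A_0)P_0'+W_0P_0=0\ .
\]
\end{lemma}

\begin{proof}
By \eqref{toda}, \eqref{toda2} and \eqref{Aj}, for $0\leq j<n$,
\[
W_j'=2W_j(A_j-A_{j+1})\ ,\qquad A_{j+1}'=\tfrac12(W_j-W_{j+1})\ .
\]
The first claim is clear for $j=n$ and $j=n-1$. For $j\leq n-2$ we
differentiate \eqref{Pj} and use descending induction, obtaining
\[
P_j'=-\tfrac12W_jP_{j+1}
+\tfrac12W_{j+1}\bigl[P_{j+1}-(k-A_{j+2})P_{j+2}
+\tfrac14W_{j+2}P_{j+3}\bigr]\ .
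\]
The bracket vanishes by \eqref{Pj}. It follows that
$P_0''=-W_0(A_0-A_1)P_1+\frac14W_0W_1P_2$, and therefore
\[
P_0''+2(k-A_0)P_0'=-W_0\bigl[(k-A_1)P_1-\tfrac14W_1P_2\bigr]=-W_0P_0\ .
\qedhere
\]
\end{proof}

\begin{proof}[Proof of Lemma~\ref{chain}]
Take $n$ and $u$ from Lemma~\ref{poly}. Since $B+V$ is not constant,
$n\geq1$. The function $w:=E-B-V$ satisfies
\[
2B+gw=c\ ,
\]
where the constant $c$ equals $2E$, $2B$, $E$ in the models (I), (II),
(III) respectively. It is positive. In (II) this follows from (H1). In
(I) the form of $h(k)$ is at least $\|\psi'\|^2$. In (III) it equals
$\|\psi'+(k-A)\psi\|^2$, and $e^{-kx+\Phi}\notin L^2$. We define $b>0$ by
$c=2b(1+gn)$.

Comparing powers of $k$ in \eqref{equ} gives $w=-2u_1'$ and, with
$u_{n+1}:=0$,
\begin{equation}\label{system}
A'=\tfrac c2+gu_1'\ ,\qquad
u_i''=2Au_i'+2u_1'u_i-2u_{i+1}'\quad(1\leq i\leq n)\ .
\end{equation}
This is a closed polynomial system for $(A,u_i,u_i')$.

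A sum $\sum_ip_i/(k-\kappa_i)$ with positive $p_i$ and distinct real
$\kappa_i$ has a finite Jacobi continued fraction (see \cite{Mos}). This
means that there are real numbers $A_1,\dots,A_n$ and positive numbers
$W_0,\dots,W_{n-1}$ for which the polynomials \eqref{Pj} satisfy
\[
P_0=\prod_i(k-\kappa_i)\ ,\qquad
\frac{W_0P_1}{2P_0}=\sum_i\frac{p_i}{k-\kappa_i}\ .
\]
We take these numbers, with $A_0=0$ and $v_j=2(A_j-A_{j+1})$, as initial
data at $x=0$ for the chain of length $n$.

By Lemma~\ref{laplace} and \eqref{Aj}, $A_0$ and the coefficients of
$P_0$ also solve \eqref{system}. By Lemma~\ref{poly}(i) they have the same
initial data as $A$ and the coefficients of $u$. By uniqueness $A=A_0$
and $u=P_0$, whence $w=W_0$. Finally, Remark~\ref{bounded} gives
$\langle B\rangle=(c-2bgn)/2=b$.
\end{proof}

\section{Proof of Theorem~\ref{rigid}}

\subsection{The set of common solutions}

We regard the two chains as a single system on $\cP:=\cP_m\times\cP_n$.
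Its vector field $D$ is polynomial in $z=(W,v,\widetilde W,\tilde v)$,
and we denote its equilibrium by $z_*$. The function
\[
G:=G_m+G_n=K-2b\ln\tau\ ,\qquad K:=K_m+K_n\ ,\qquad\tau:=\tau_m\tau_n\ ,
\]
is conserved and has compact sublevels. Both $K$ and $\tau$ are
polynomials in $z$.

Let $\Sigma\subset\cP$ be the set of initial data for which
$\widetilde W_0-W_0$ is constant along the solution. It is invariant, and
we have to prove that $\Sigma=\{z_*\}$. Since solutions are analytic,
\[
\Sigma=\bigl\{z\in\cP\,:\,D^l(\widetilde W_0-W_0)(z)=0\
\text{ for all } l\geq1\bigr\}\ .
\]
By Hilbert's basis theorem finitely many of these polynomial equations
suffice. So $\Sigma$ is semialgebraic and closed in $\cP$. Taking averages
along a solution, we see that
\begin{equation}\label{same}
W_0-2bm=\widetilde W_0-2bn\qquad\text{on }\Sigma\ .
\end{equation}

\subsection{Solutions close to the minimum of the energy}

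\begin{lemma}\label{isolated}
The point $z_*$ is isolated in $\Sigma$.
\end{lemma}

We first compute the frequencies. In the chain of length $n$, linearized
at the equilibrium, the variation $\eta$ of $W$ satisfies
\begin{equation}\label{linear}
\eta''=-2b\Lambda_n\eta\ ,\qquad\Lambda_n:={\rm diag}(\nu)\,S_n\ .
\end{equation}
The variation of $v_j$ is $\eta_j'/(2b\nu_j)$.

\begin{lemma}\label{frequencies}
The eigenvalues of $\Lambda_n$ are positive and simple, and they are
roots of
\begin{equation}\label{R}
R_n(t):=\sum_{j=0}^n\left[\binom nj+g\binom n{j+1}\right]
\frac{(-t)^j}{j!}\ .
\end{equation}
\end{lemma}

\begin{proof}
The matrix $\Lambda_n$ is similar to a positive definite symmetric
matrix. Let $\Lambda_n\eta=t\eta$ with $\eta\neq0$. Put $y_0:=0$,
$y_i:=\eta_{n-i}$ for $1\leq i\leq n$, and $y_{n+1}:=(1-g)y_n$. The
eigenvalue equation becomes
\[
iy_{i+1}=(2i-t)y_i-iy_{i-1}\ ,\qquad1\leq i\leq n\ .
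\]
This is the recurrence of the Laguerre polynomials
$L^{(1)}_{i-1}(t)=\sum_j\binom i{j+1}(-t)^j/j!$. Hence
$y_i=y_1L^{(1)}_{i-1}(t)$ with $y_1\neq0$, and the eigenvalue is simple.
The definition of $y_{n+1}$ now gives
$L_n^{(1)}(t)-(1-g)L_{n-1}^{(1)}(t)=0$, which is $R_n(t)=0$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{isolated}]
By Lemma~\ref{irreducible} in Appendix~\ref{arith}, $R_m$ and $R_n$ are
irreducible over $\Q$. Since their degrees differ, they have no common
root. Thus the characteristic polynomials $\chi_m$ and $\chi_n$ of
$\Lambda_m$ and $\Lambda_n$ are coprime.

Suppose that $z_l\in\Sigma\setminus\{z_*\}$ and $z_l\to z_*$. Along a
subsequence, $(z_l-z_*)/|z_l-z_*|$ converges to a unit vector. By
differentiable dependence on initial data, $(z_l(x)-z_*)/|z_l-z_*|$ then
converges to a nonzero solution of the linearized system. Let $\eta$ and
$\tilde\eta$ be its components along $W$ and $\widetilde W$. By
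\eqref{same}, $\eta_0=\tilde\eta_0$.

By \eqref{linear} and the Cayley--Hamilton theorem, this function is
annihilated by both $\chi_m(-\partial_x^2/2b)$ and
$\chi_n(-\partial_x^2/2b)$. So it vanishes identically. The matrices in
\eqref{linear} are tridiagonal with nonzero off-diagonal entries, so the
other components of $\eta$ and $\tilde\eta$ vanish one after the other.
Then the variations of $v$ and $\tilde v$ vanish too, a contradiction.
\end{proof}

\subsection{Solutions away from the minimum of the energy}

Assume by contradiction that $\Sigma':=\Sigma\setminus\{z_*\}$ is not
empty. It is invariant and semialgebraic, and by Lemma~\ref{isolated} it
is closed in $\cP$. Hence $G$ attains its minimum $\gamma$ over $\Sigma'$
at some point $z_0$.

\begin{lemma}\label{tau}
The function $\tau$ is not constant along the orbit of $z_0$.
\end{lemma}

\begin{proof}
By \eqref{toda} and \eqref{Snu}, along the chain of length $n$,
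\[
(\ln\tau_n)''=\nu\cdot\tilde v'=-(1+gn)(\widetilde W_0-2bn)\ ,
\]
and similarly for the chain of length $m$. Adding and using \eqref{same},
\[
(\ln\tau)''=-\bigl(2+g(m+n)\bigr)(W_0-2bm)\ .
\]
If $\tau$ were constant, $W_0$ and $\widetilde W_0$ would be constant, and
$z_0=z_*$ by Remark~\ref{bounded}.
\end{proof}

Let $Y\subset\R^2$ be the image of $\Sigma'$ under the polynomial map
$(\tau,K)$. By the Tarski--Seidenberg theorem, a polynomial image of a
semialgebraic set is semialgebraic \cite[Sect.~2.2]{BCR}. So $Y$ is
defined by a finite combination of sign conditions on nonzero
polynomials. Let $F$ be the product of these polynomials. Near a point
where $F\neq0$ all the signs are constant, so $F$ vanishes at every point
of $Y$ which is not interior.

By the definition of $\gamma$,
\[
Y\subset\{(\tau,K)\,:\,\tau>0\ ,\ K\geq\gamma+2b\ln\tau\}\ .
\]
By conservation of $G$ and Lemma~\ref{tau}, $Y$ contains an arc of the
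curve $K=\gamma+2b\ln\tau$. No point of this arc is interior to $Y$.
Therefore
\[
F(\tau,\gamma+2b\ln\tau)=0
\]
on an interval, and by analyticity for all $\tau>0$. The left hand side is
a nontrivial finite linear combination of the functions
$\tau^i(\ln\tau)^j$. These have different orders of growth as
$\tau\to\infty$, so the combination cannot vanish identically. This
contradiction shows that $\Sigma=\{z_*\}$ and proves Theorem~\ref{rigid}.
\qed

\appendix

\section{Irreducibility of the polynomials $R_n$}\label{arith}

For $g=0$ and $g=1$, $R_n$ is a Laguerre polynomial and its
irreducibility goes back to Schur. The following proof, valid for every
integer $g$, is Coleman's argument for the Taylor polynomials of the
exponential \cite{Col}.

\begin{lemma}\label{irreducible}
For every $n\geq1$ and every integer $g$, the polynomial \eqref{R} is
irreducible over $\Q$.
\end{lemma}

\begin{proof}
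Let $p$ be a prime dividing $n$, and write
$n=d_1p^{e_1}+\dots+d_rp^{e_r}$ with $e_1>\dots>e_r\geq1$ and
$1\leq d_i<p$. Put $n_0:=0$ and $n_i:=n_{i-1}+d_ip^{e_i}$. If $\sigma(j)$
is the sum of the digits of $j$ in base $p$, then the $p$-adic valuation
of $1/j!$ is $(\sigma(j)-j)/(p-1)$. For $n_{i-1}\leq j\leq n_i$,
\[
\sigma(j)=\sigma(n_{i-1})+\sigma(j-n_{i-1})
\geq\sigma(n_{i-1})+(j-n_{i-1})p^{-e_i}\ ,
\]
with equality at both ends. So the Newton polygon of
$\sum_{j\leq n}t^j/j!$ has its vertices over the $n_i$, and its slopes are
\begin{equation}\label{slopes}
-\frac{1+p+\dots+p^{e_i-1}}{p^{e_i}}\ ,\qquad i=1,\dots,r\ .
\end{equation}

The brackets in \eqref{R} are integers. By Lucas' theorem
$\binom n{n_i}\equiv1$ and $\binom n{n_i+1}\equiv0$ modulo $p$; the
second congruence holds because the last digit of $n_i+1$ is $1$, while
that of $n$ is $0$. Hence the brackets are prime to $p$ at the vertices,
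and $R_n$ has the same Newton polygon.

The fractions \eqref{slopes} are reduced. So the valuation of every root
of $R_n$ in $\overline{\Q}_p$ has denominator divisible by $p^{e_r}$. A
root of an irreducible polynomial of degree $d$ over $\Q_p$ has valuation
in $\frac1d\mathbb Z$. It follows that $p^{e_r}$ divides the degree of
every factor of $R_n$ over $\Q$. As this holds for all primes dividing
$n$, that degree is a multiple of $n$.
\end{proof}

\section{Fields with one flat band}\label{examples}

We check that the bound in Theorem~\ref{main} cannot be lowered. Take a
solution of the chain of length $n$ with $g=2$, $0$ or $1$, and put
$B:=A_0'$ as in \eqref{Aj}. Choose
\[
\begin{array}{lll}
g=2: & E=(2n+1)b\ , & V=0\ ;\\
g=0: & E=(2n+1)b\ , & V=2bn-W_0\ ;\\
g=1: & E=(2n+2)b\ , & V=B\ .
\end{array}
\]
In each case $E-B-V=W_0$. By Lemma~\ref{laplace}, $\psi=e^{kx-\Phi}P_0$
solves $h(k)\psi=E\psi$. Since $B-b=\frac g2(S_n^{-1}v')_0$, we have
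$A_j(x)=bx+O(1)$ for all $j$. Thus $\psi$ and $\psi'$ have Gaussian decay
for every real $k$, and $E$ is an eigenvalue of $H$.

The chain is Hamiltonian in the variables $(\ln W,S_n^{-1}v)$, and by
Lemma~\ref{frequencies} its largest frequency is simple. Lyapunov's centre
theorem gives nonconstant periodic solutions arbitrarily close to the
equilibrium. For them $W_0$ is not constant and $B>0$, so (H1)--(H3) hold.
By Theorem~\ref{main}, $E$ is the only eigenvalue of these operators.

For instance, for $n=1$ and $g=2$ the formulae are
\[
(\ln W_0)''=6b-3W_0\ ,\qquad B=3b-W_0\ ,\qquad
\psi=\Bigl(k-A+\frac{W_0'}{2W_0}\Bigr)e^{kx-\Phi}\ .
\]

\end{document}
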